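\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title[Polylogarithmic bounds along the shifted primes]{Polylogarithmic bounds for multiple recurrence along the shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $k$ there is $c>0$ such that, for large $N$, every subset of $\{1,\dots,N\}$ of density at least $(\log N)^{-c}$ contains an arithmetic progression of length $k+1$ whose common difference is $p-1$ for a prime $p$. The same is true for $p+1$, and for any fixed power of $p\pm1$. For length four or more, earlier work required density $\exp(-(\log\log\log N)^c)$. In ergodic terms, a set of measure $\delta$ has a multiple return of measure at least $\exp(-\delta^{-C})$ at a shifted prime time of size at most $\exp(\delta^{-C})$. The main ingredients are an almost periodicity theorem for dual functions of arbitrary order and a concentration estimate for the sieve along dilated progressions.
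\end{abstract}

\maketitle

\section{Introduction}
\subsection{Results about the primes}
The \emph{von Mangoldt function} $\Lambda$ equals $\log p$ at the powers of a prime $p$ and vanishes at all other integers. To place a prime in the common difference of a progression, one first replaces $\Lambda$ by a simpler function, measuring the error in a Gowers norm (see Section~\ref{sec:notation}). Frantzikinakis, Host and Kra~\cite{FHK} did this with an estimate of Green and Tao for the third norm. Much more accurate approximations are now known for all the norms, and we begin with the one we need.

Given $M\geq3$, put $Z=\exp((\log M)^{1/10})$ and
$$
\Lambda_Z(n)=\prod_{p\leq Z}\frac{p}{p-1}\one_{p\nmid n}.
$$
Suppose that there is an exceptional (Siegel) zero $\beta<1$ at level $Z$, in the sense of \cite[Definition~2.1]{TT}. It belongs to a real primitive character $\chi$ of conductor $q_0\leq Z$, and classically $1-\beta\gg1/q_0$. In this case put
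$$
\Lambda^\sharp(n)=\Lambda_Z(n)\bigl(1-\chi(n)n^{\beta-1}\bigr)\qquad(n\geq1).
$$
Otherwise put $\Lambda^\sharp=\Lambda_Z$ and $q_0=\infty$.

\begin{theorem}[\bf Leng; Matthiesen, Ter\"av\"ainen and Wang; Tao and Ter\"av\"ainen]\label{T:primes}
For every $s\geq2$ there is $c_s>0$ such that
$$
\|\Lambda-\Lambda^\sharp\|_{U^s[M]}\ll_s\exp\bigl(-(\log M)^{c_s}\bigr),
\qquad
\|\Lambda^\sharp-\Lambda_Z\|_{U^s[M]}\ll_s q_0^{-c_s}.
$$
\end{theorem}

The first estimate is \cite[Proposition~4.6]{MTW}, which rests on~\cite{Le}. The second is \cite[Theorem~2.5]{TT}.

\subsection{Multiple recurrence along primes}
Fix integers $k,m\geq1$ and a sign $\tau\in\{-1,1\}$. We study the configurations
\begin{equation}\label{E:pattern}
x,\quad x+(p+\tau)^m,\quad\dots,\quad x+k(p+\tau)^m\qquad(p\text{ prime}).
\end{equation}
Every set of positive upper density contains one. For $m=1$ this was shown by S\'ark\"ozy~\cite{Sa} when $k=1$ and in~\cite{FHK} when $k=2$. The general case is due to Wooley and Ziegler~\cite{WZ}; see also~\cite{FHK2}.

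It is natural to ask what density is needed inside $[N]=\{1,\dots,N\}$. The following results concern $\tau=-1$. For $k=m=1$, Green~\cite{Gr} showed that $N^{-c}$ suffices. The first bounds for longer progressions were given by Tao and Ter\"av\"ainen~\cite{TT}. The best ones known to us are those of Krause, Mousavi, Tao and Ter\"av\"ainen~\cite{KMTT}:
$$
\begin{array}{ll}
\exp(-(\log\log N)^c)&\text{for }k=2,\ m=1,\\[2pt]
\exp(-(\log\log\log N)^c)&\text{for }k\geq3,\ m=1,\\[2pt]
(\log\log\log N)^{-c}&\text{for }k\geq2,\ m\geq2.
\end{array}
$$

These are deduced from bounds for unrestricted differences by the $W$-trick, which loses a logarithm. One restricts the difference to multiples of $W=\prod_{p\leq w}p$, which forces $w\ll\log N$, and the primes above $w$ then cause an error $w^{-c}$. This error has to be smaller than the proportion of progressions that lie in the set. By Behrend's construction, that proportion can be smaller than any power of the density. So this route cannot reach density $(\log N)^{-c}$, however good the unrestricted bound is. Even the recent quasipolynomial bound in Szemer\'edi's theorem~\cite{OA} leads only to $\exp(-(\log\log N)^c)$.

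We remove this obstruction for progressions of every length.

\begin{theorem}\label{T:density}
There is $c=c(k,m)>0$ such that, for all sufficiently large $N$, every $A\subset[N]$ with $|A|\geq N(\log N)^{-c}$ contains a configuration~\eqref{E:pattern}.
\end{theorem}

The ergodic counterpart is a quantitative form, for all orders, of the recurrence theorem in~\cite{FHK}. We write $\pi(M)$ for the number of primes up to $M$.

\begin{theorem}\label{T:recurrence}
There is $C=C(k,m)$ with the following property. Let $(X,\mathcal X,\mu,T)$ be a measure preserving system, $0<\delta\leq1/2$, and $A\in\mathcal X$ with $\mu(A)\geq\delta$. Then for every $M\geq\exp(\delta^{-C})$,
$$
\frac1{\pi(M)}\sum_{p\leq M}\mu\bigl(A\cap T^{-(p+\tau)^m}A\cap\dots\cap T^{-k(p+\tau)^m}A\bigr)\geq\exp(-\delta^{-C}).
$$
\end{theorem}

\subsection{Almost periodicity along progressions}
Our main tool concerns the functions against which Gowers uniformity is tested. We call a function \emph{bounded} if its modulus is at most $1$.

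\begin{definition}\label{D:dual}
Let $t\geq0$ be an integer and $S\geq0$. The class $\cD_t(N,S)$ of \emph{dual functions} is the convex hull of the functions on $[N]$ of the form
\begin{equation}\label{E:dual}
\phi(x)=\sum_{h\in[N]^t}\nu(h)\,b(h)\prod_{\omega\in\{0,1\}^t\setminus\{0\}}f_\omega(x+\omega\cdot h),
\end{equation}
where $\nu$ is a probability distribution on $[N]^t$ with $\nu\leq e^SN^{-t}$, and $b\colon[N]^t\to\mathbb C$ and $f_\omega\colon\Z\to\mathbb C$ are bounded.
\end{definition}

In particular $\cD_0(N,S)$ consists of constants. A finite arithmetic progression $P$ is \emph{admissible} if it is a singleton or its common difference is an $m$-th power. We put $\ell(P)=1+\log|P|$.

\begin{theorem}\label{T:periodic}
For every $t\geq1$ there is $C=C(t,m)$ such that the following holds. If $\phi\in\cD_t(N,0)$ and $0<\varepsilon\leq1/2$, then $[N]$ has a partition $\cP$ into admissible progressions $Q$ with $\ell(Q)\geq\varepsilon^C\ell([N])$ such that
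$$
\norm{\phi-\E(\phi\,|\,\cP)}_{1}\leq\varepsilon.
$$
\end{theorem}

The point is that the loss is polynomial in $\varepsilon$. Gowers's local inverse theorem~\cite{Go} has a polynomial loss, but gives a correlation and not an approximation. The method of Leng, Sah and Sawhney~\cite{LSS2} gives an approximation with a quasipolynomial loss. We use their inverse theorem~\cite{LSS1}, but only for a few frequencies, selected by random sampling in the spirit of Croot and Sisask~\cite{CS} and by Chang's lemma~\cite{Ch}. Almost periodicity and the inverse theorem are also combined in~\cite{OA}, whose results we do not use.

We prove Theorem~\ref{T:periodic} in Section~\ref{sec:periodic}. In Section~\ref{sec:regular} we combine it with the density increment strategy of Heath-Brown and Szemer\'edi~\cite{HB,Sz}. This yields a progression on which a set of density $\delta$ contains a proportion $\gg\delta^{k+1}$ of all configurations with unrestricted $m$-th power differences. On such a progression an error $w^{-c}$ is affordable. However, its length is far smaller than its common difference, so we cannot count primes along it, and such progressions form a very sparse family. Lemma~\ref{L:dilates} deals with this: the sieve is uniform along all but a still sparser family of progressions. We assemble these results in Section~\ref{sec:recurrence}.

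\section{Notation and Gowers norms}\label{sec:notation}

We write $\E$ for averages, $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance from a real number $x$ to $\Z$. The norms $\norm{\cdot}_1$ and $\norm{\cdot}_2$ refer to the uniform probability measure. For a partition $\cP$, the function $\E(f\,|\,\cP)$ equals on each part the average of $f$ over that part. Constants may depend on $k$, $m$ and the orders or degrees $r,s,t,u$. The letters $c,C$ may change value, while numbered constants are fixed.

A progression $\{a+dn:n\in[L]\}$ is identified with $[L]$. If it is admissible, this identification sends admissible progressions in $[L]$ to admissible progressions.

For $s\geq2$, the Gowers norm $\norm f_{U^s[N]}$ is the $2^s$-th root of the average of
$$
\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}f(x+\omega\cdot h)
$$
over those $(x,h)\in\Z^{s+1}$ for which all the vertices $x+\omega\cdot h$ lie in $[N]$. Here $\mathcal C$ is complex conjugation. There are $\asymp N^{s+1}$ such parallelepipeds.

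For $f_0,\dots,f_k$ supported in $[N]$ and $M=\lfloor N^{1/m}\rfloor$, put
$$
\cA_N(\theta;f_0,\dots,f_k)=\E_{x\in[N]}\E_{n\in[M]}\,\theta(n)\prod_{i=0}^kf_i(x+in^m).
$$
We write $\cA_N(\theta;f)$ when all $f_i$ equal $f$, and $\cA_N(\theta;A)$ when $f=\one_A$. There are $s\geq2$ and $\kappa>0$, fixed from now on, such that for bounded $f_i$ and arbitrary $\theta$,
\begin{align}
|\cA_N(\theta;f_0,\dots,f_k)|&\ll\norm\theta_{U^s[M]},\label{E:weight}\\
|\cA_N(1;f_0,\dots,f_k)|&\ll\min_i\norm{f_i}_{U^s[N]}^\kappa+N^{-\kappa}.\label{E:control}
\end{align}
For $m=1$ these are the usual generalized von Neumann inequalities. For general $m$, \eqref{E:weight} is \cite[Theorem~4.2]{Te}. The bound \eqref{E:control} is the case of \cite[Theorem~1.1]{KKL} in which the dimension is one and the polynomials have the same degree and distinct leading coefficients.

We use the terminology of \cite{GT1,LSS1} for nilmanifolds. A \emph{nilsequence of degree $r$ and size $R$} is a function $x\mapsto F(g(x)\Gamma)$ on $\Z$. Here $G/\Gamma$ is a filtered nilmanifold of degree $r$, dimension at most $R$ and complexity at most $e^R$; the sequence $g$ is polynomial; and $F$ is bounded and $e^R$-Lipschitz.

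\begin{theorem}[\bf Leng, Sah and Sawhney {\cite[Theorem~1.2]{LSS1}}]\label{T:inverse}
If $R\geq2$ and $f$ is bounded with $\norm f_{U^{r+1}[N]}\geq e^{-R}$, then there is a nilsequence $\psi$ of degree $r$ and size $R^C$ with $|\E_{x\in[N]}f(x)\overline{\psi(x)}|\geq\exp(-R^C)$.
\end{theorem}

We also need Schmidt's theorem, in the form of \cite[Proposition~2.2]{LSS2}: for $r\geq1$ and real $\alpha_1,\dots,\alpha_K$,
\begin{equation}\label{E:schmidt}
\min_{1\leq d\leq N}\max_{i}\|\alpha_id^r\|\ll KN^{-c/K^2}.
\end{equation}

Finally, a set of frequencies is \emph{dissociated} if it satisfies no nontrivial relation with coefficients $0,\pm1$. Let $\sigma$ be a function on $\Z/N\Z$ with $\sum|\sigma|\leq1$ and $|\sigma|\leq e^S/N$. Chang's lemma (\cite{Ch}, \cite[Section~4.6]{TV}) states that every dissociated $\Delta\subset\frac1N\Z/\Z$ satisfies
\begin{equation}\label{E:chang}
\sum_{\xi\in\Delta}\Bigl|\sum_y\sigma(y)e(\xi y)\Bigr|^2\ll1+S.
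\end{equation}
This is the dual form of Rudin's inequality with exponent $2+S$.

\section{Some lemmas}

\subsection*{Nilsequences}
A \emph{cube of side $L$} in $\Z^n$ is a set $\{z+dv:v\in[L]^n\}$, where $d$ is a positive $m$-th power. An \emph{$R$-tiling} of $[N]^n$ is a family of disjoint cubes in $[N]^n$ covering all but a proportion $e^{-R}$ of it. The next two lemmas extend \cite[Section~2]{LSS2} to several variables, by the same method.

\begin{lemma}\label{L:poly}
For $r\geq0$ there is $C$ with the following property. Let $R\geq2$ and $\log N\geq R^C$. Let $P_1,\dots,P_K$ be real polynomials of degree at most $r$ in $n$ variables, where $K,n\leq R$. Then $[N]^n$ has an $R$-tiling by cubes of side at least $N^{1/R^C}$, on each of which
$$
|P_i(z+dv)-I_i(v)-\alpha_i|\leq e^{-R}\qquad(i\leq K)
$$
for some constants $\alpha_i\in[0,1)$ and some polynomials $I_i$ with integer coefficients and $\deg I_i\leq\deg P_i$.
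\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. The monomials of degree $r$ in the $P_i$ have at most $R^{r+1}$ coefficients $\alpha$. By \eqref{E:schmidt} with exponent $mr$, there is an $m$-th power $d\leq N^{1/2}$ with
$$
\|\alpha d^r\|\ll R^{r+1}N^{-c/R^{2r+2}}
$$
for all of them. Let $L=\lfloor N^{1/R^{C'}}\rfloor$, where $C'$ is large and $C$ is larger still. Then $[N]^n$ has a $2R$-tiling by cubes of side $L$ and difference $d$. On each cube, the homogeneous part of degree $r$ of $P_i(z+dv)$ is within $e^{-2R}$ of a form with integer coefficients. Now apply the induction hypothesis on $[L]^n$ to the remaining terms, with $2R$ in place of $R$.
\end{proof}

\begin{lemma}\label{L:nil}
For $r\geq1$ there is $C$ with the following property. Let $R\geq2$ and $\log N\geq R^C$. Let $\psi_1,\dots,\psi_K$ be nilsequences of degree $r$ and size $R$, and let $\lambda_1,\dots,\lambda_K\colon\Z^n\to\Z$ be affine forms, where $K,n\leq R$. Then $[N]^n$ has an $R$-tiling by cubes of side at least $N^{1/R^C}$, on each of which every $\psi_i\circ\lambda_i$ varies by at most $e^{-R}$.
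\end{lemma}

\begin{proof}
Consider one of the groups, with filtration $G=G_1\supset\dots\supset G_{r+1}=\{1\}$. Use its Mal'cev coordinates $g=\prod_a\exp(y_aX_a)$, in which $\Gamma$ is the set of integer points. Say that $y_a$ has level $j$ if $\exp X_a\in G_j\setminus G_{j+1}$. We use three standard facts.
\begin{enumerate}
\item The polynomial maps $\Z^n\to G$ form a group. A map is polynomial if and only if, for each $j$, its coordinates of level $j$ are polynomials of degree at most $j$ \cite[Section~6]{GT1}.
\item Right multiplication by $g'\in G_j$ fixes the coordinates of level less than $j$, and adds those of $g'$ to the coordinates of level $j$.
\item If two elements have coordinates in $[-2,2]$ that differ by at most $\rho$, their distance is at most $\rho\exp(R^{O(1)})$ \cite[Lemma~B.3]{Le}.
\end{enumerate}

Let $R'$ be a large power of $R$, and start from the polynomial maps $g_i\circ\lambda_i$ that define $\psi_i\circ\lambda_i$. For $j=1,\dots,r$ in turn, do the following on each current cube. Apply Lemma~\ref{L:poly}, with parameter $R'$, to the coordinates of level $j$ of all $K$ maps. On each resulting cube, multiply each map on the right by the corresponding product $\prod_a\exp(-I_a(v)X_a)$ over the coordinates of level $j$.

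This product is a polynomial map with values in $\Gamma\cap G_j$. So the new map is polynomial and is unchanged modulo $\Gamma$. By (2), its coordinates of level at most $j$ are within $e^{-R'}$ of constants in $[0,1)$. After $r$ stages this holds for all coordinates, and the uncovered proportion is at most $re^{-R'}$. We conclude by (3) and the Lipschitz bound.
\end{proof}

Let $u\geq0$, and let $\mathbf f=(f_\omega)_{\omega\in\{0,1\}^u}$ be a family of bounded functions on $\Z$. For $h\in[N]^u$ and $\xi\in\frac1{2N}\Z/\Z$, put
$$
\widehat{\mathbf f}(h,\xi)=\E_{x\in[2N]}\,e(-\xi x)\prod_\omega f_\omega(x+\omega\cdot h).
$$
The next lemma says that a short list of nilsequences accounts for nearly all the large values of $\widehat{\mathbf f}$.

\begin{lemma}\label{L:cover}
For $R\geq2$ there is a list of at most $\exp(R^C)$ families $\boldsymbol\psi=(\psi_\omega)$ of nilsequences of degree $u+1$ and size $R^C$ such that the following holds for all but $e^{-R}N^u$ points $h\in[N]^u$. Whenever $|\widehat{\mathbf f}(h,\xi)|\geq e^{-R}$, some $\boldsymbol\psi$ in the list satisfies $|\widehat{\boldsymbol\psi}(h,\xi)|\geq\exp(-R^C)$.
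\end{lemma}

\begin{proof}
Given frequencies $\xi(h)$ and a bounded function $b$, let
$$
\mathcal L(\mathbf f)=\E_{h\in[N]^u}\,b(h)\,\widehat{\mathbf f}(h,\xi(h)).
$$
This depends only on the values of $f_0$ on $[2N]$ and of the other $f_\omega$ on $[N']$, where $N'=(u+2)N$. Truncate the functions accordingly and embed them in $\Z/2^{u+3}N'\Z$. Then $|\widehat{\mathbf f}(h,\xi)|\ll\|\prod_\omega f_\omega(\cdot+\omega\cdot h)\|_{U^2}$. Averaging the fourth power over all $h$ in the group and applying the Gowers--Cauchy--Schwarz inequality, we get for the truncated functions
\begin{equation}\label{E:gcs}
|\mathcal L(\mathbf f)|\ll\min_\omega\norm{f_\omega}_{U^{u+2}[N']}.
\end{equation}

Suppose that $|\mathcal L(\mathbf f)|\geq e^{-R'}$ with $R'\geq2$, and fix $\omega$. We replace $f_\omega$ by a nilsequence, using the device called stashing by Manners~\cite{Ma}. By linearity,
$$
\mathcal L(\mathbf f)=\frac1{2N}\sum_yf_\omega(y)D(y),
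$$
where $D$ is bounded, does not depend on $f_\omega$, and is supported in $[N']$ (in $[2N]$ if $\omega=0$). By Cauchy--Schwarz, replacing $f_\omega$ by $\overline D$ gives a value $\gg e^{-2R'}$. Hence $\norm D_{U^{u+2}[N']}\gg e^{-2R'}$ by \eqref{E:gcs}. By Theorem~\ref{T:inverse}, replacing $f_\omega$ by a suitable nilsequence of size $R'^{O(1)}$ gives a value of modulus at least $\exp(-R'^{O(1)})$. Doing this for each of the $2^u$ indices, we obtain a constant $C'$ such that $|\mathcal L(\mathbf f)|\geq e^{-2R}$ implies
\begin{equation}\label{E:stash}
|\mathcal L(\boldsymbol\psi)|\geq2\exp(-R^{C'})
\end{equation}
for some family $\boldsymbol\psi$ of size $R^{C'}$.

Call $(h,\xi)$ \emph{large} if $|\widehat{\mathbf f}(h,\xi)|\geq e^{-R}$. By Parseval's identity there are at most $e^{2R}N^u$ large pairs. Starting from the empty list, call a pair \emph{covered} if $|\widehat{\boldsymbol\psi}(h,\xi)|\geq\exp(-R^{C'})$ for some $\boldsymbol\psi$ in the list. Suppose that more than $e^{-R}N^u$ points $h$ belong to an uncovered large pair $(h,\xi(h))$. Choose $b$ supported on these points with $\mathcal L(\mathbf f)\geq e^{-2R}$, and add the family in \eqref{E:stash} to the list. It covers at least $\exp(-R^{C'})N^u$ new large pairs. So the process stops within $\exp(R^{C'}+2R)$ steps.
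\end{proof}

\subsection*{Sifted sets}
We need only a crude form of Brun's sieve.

\begin{lemma}\label{L:brun}
Fix $n\geq1$, let $X$ be large, and let $\mathcal B\subset[-X,X]^n$ be convex. For each prime $p\leq\exp((\log X)^{1/8})$ let $\Omega_p\subset(\Z/p\Z)^n$ have density $\omega_p\leq(\log X)^{1/8}/p$. Then the number of integer points of $\mathcal B$ that avoid every $\Omega_p$ is
$$
\operatorname{vol}(\mathcal B)\prod_p(1-\omega_p)+O_n\bigl(X^ne^{-\sqrt{\log X}}\bigr).
$$
\end{lemma}

\begin{proof}
Apply the Bonferroni inequalities at depths $j-1$ and $j$, where $j=\lceil\sqrt{\log X}\rceil$. Every squarefree modulus $q$ that occurs is at most $\exp((\log X)^{3/4})$. The number of points lying in $\Omega_p$ for all $p\mid q$ is $\operatorname{vol}(\mathcal B)\prod_{p\mid q}\omega_p+O(q^nX^{n-1})$, so the remainders total $O(X^{n-1/2})$. The truncated main terms differ from the full product by at most $(\sum_p\omega_p)^j/j!\leq e^{-j}$.
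\end{proof}

Given a finite set $\cR$ of primes and a \emph{nonzero} class $r_p$ modulo each $p\in\cR$, put
$$
\theta_\cR(n)=\prod_{p\in\cR}\frac p{p-1}\one_{n\not\equiv r_p\ (\mathrm{mod}\ p)}.
$$
Every nonzero value of this function is at least $1$. The following estimate is a variant of those in \cite[Section~5]{TT}.

\begin{lemma}\label{L:large}
Let $X$ be large. Suppose that $z\geq2$ and all primes in $\cR$ are at most $\exp((\log X)^{1/8})$, as is $z$. If $\cR'=\{p\in\cR:p\leq z\}$, then
$$
\norm{\theta_\cR-\theta_{\cR'}}_{U^s[X]}\ll z^{-1/2^s}\log z.
$$
\end{lemma}

\begin{proof}
Expand the $2^s$-th power of the norm as a signed sum over sets $I\subset\{0,1\}^s$, with $\theta_\cR$ at the vertices in $I$ and $\theta_{\cR'}$ at the others. By Lemma~\ref{L:brun}, the term indexed by $I$ is
$$
\beta'\prod_{p\in\cR\setminus\cR'}\beta_p(I)+O\bigl((\log X)^{2^s}e^{-\sqrt{\log X}}\bigr).
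$$
Here $\beta'\ll(\log z)^{2^s}$ is the contribution of $\cR'$ and does not depend on $I$. The forms $x+\omega\cdot h$ are pairwise independent modulo $p$, so
$$
\beta_p(I)=(1-1/p)^{-|I|}\bigl(1-|I|/p+O(p^{-2})\bigr)=1+O(p^{-2}).
$$
Thus each term is $\beta'+O((\log z)^{2^s}/z)$, and the signs sum to zero.
\end{proof}

In the next lemma, the essential feature is that the exceptional proportion $1/z$ may be far smaller than any fixed power of $1/H$.

\begin{lemma}\label{L:dilates}
There is a constant $C_2\geq1$ such that the following holds for large $z$. Let $H,X$ be integers with
$$
(\log z)^{C_2}\leq w\leq H\leq z\leq\exp((\log X)^{1/10}),
$$
and let $\cR\subset(w,z]$. Then all but $X/z$ integers $a\in[X]$ satisfy
$$
Y(a):=\norm{j\mapsto\theta_\cR(aj)-1}_{U^s[H]}^{2^s}\leq w^{-1/4}.
$$
\end{lemma}

\begin{proof}
By Mertens's theorem $\theta_\cR\leq\log z$. Put $B=(\log z)^{2^s}$. We first take $a$ uniformly distributed modulo $\prod_{p\in\cR}p$, so that its residues modulo the different primes are independent.

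\emph{The mean.} Parallelepipeds in $[H]$ with a repeated vertex form a proportion $O(1/H)$, and so contribute $O(B/w)$ to $\E Y$. Suppose that the vertices $j_\omega$ are distinct. For $I\subset\{0,1\}^s$,
$$
\E\prod_{\omega\in I}\theta_\cR(aj_\omega)=\prod_{p\in\cR}(1-n_p/p)(1-1/p)^{-|I|},
$$
where $n_p$ is the number of distinct nonzero classes modulo $p$ among the $j_\omega$ with $\omega\in I$. We have $n_p=|I|$ unless $p$ divides a vertex or a difference of two vertices, which happens for $O(\log z)$ primes. So the product is $1+O((\log z)/w)$. Summing over $I$ with signs gives $\E Y\ll B/w$.

\emph{Concentration.} Let $\pi_p$ be the proportion of $j\in[H]$ with $aj\equiv r_p$ modulo $p$. It depends only on $a$ modulo $p$. Since $r_p\neq0$,
$$
\pi_p\leq1/p+1/H\leq2/w,\qquad\E\pi_p\leq1/p.
$$
Deleting the indicator at $p$ from $\theta_\cR$ changes $Y$ by $O(B\pi_p)$, and the result does not depend on $a$ modulo $p$. Reveal the residues one at a time. The martingale difference of $Y$ at $p$ is then $O(B(\pi_p+\E\pi_p))$. Hence it is $O(B/w)$ and has conditional variance $O(B^2/(wp))$. Let $\rho=w^{1/3}$. If $C_2$ is large, the inequality $e^x\leq1+x+x^2$ for $|x|\leq1$ gives
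$$
\E e^{\rho Y}\leq\exp\Bigl(\rho\,\E Y+O\Bigl(\frac{\rho^2B^2}{w}\sum_{p\leq z}\frac1p\Bigr)\Bigr)\leq4.
$$
As $Y\geq0$, it follows that $\E Y^n\leq4(n/\rho)^n$ for $n=\lceil\log z\rceil$.

\emph{Passage to $[X]$.} The function $Y(a)^n$ is an average of signed sums of $2^{2^sn}$ products, each with at most $2^sn$ factors $\theta_\cR(aj)$. Each product is a constant of size at most $B^n$, times the indicator that $a$ avoids at most $2^sn$ classes modulo each $p\in\cR$. By Lemma~\ref{L:brun},
$$
\E_{a\in[X]}Y(a)^n\leq4(n/\rho)^n+O\bigl((2\log z)^{2^sn}e^{-\sqrt{\log X}}\bigr).
$$
By Markov's inequality, the proportion of $a\in[X]$ with $Y(a)>w^{-1/4}$ is at most
$$
4(nw^{-1/12})^n+\exp\bigl(O((\log X)^{1/5})-\sqrt{\log X}\bigr)\leq1/z.\qedhere
$$
\end{proof}

\section{Almost periodicity}\label{sec:periodic}

Theorem~\ref{T:periodic} follows by iterating the next lemma, which lowers the order of a dual function by one.

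\begin{lemma}\label{L:step}
For $u\geq0$ there is an integer $C$ with the following property. Let $S\geq2$ be an integer and $\phi\in\cD_{u+1}(N,S)$. Then there are a partition $\cP$ of $[N]$ into admissible progressions $Q$ with $\ell(Q)\geq S^{-C}\ell([N])$, and functions $\phi_Q\in\cD_u(|Q|,S^C)$, such that the function $\tilde\phi$ equal to $\phi_Q$ on each $Q$ satisfies $\|\phi-\tilde\phi\|_1\ll1/S$.
\end{lemma}

\begin{proof}
We may assume that $\log N$ exceeds any fixed power of $S$, since otherwise the partition into singletons works.

\emph{Step 1: isolating a convolution.} Consider first a function of the form \eqref{E:dual}, and write its summation variable as $(h,y)\in[N]^u\times[N]$. Let $\nu'$ be the marginal of $\nu$ in $h$, so that $\nu'\leq e^SN^{-u}$. Put
$$
\sigma_h(y)=\nu(h,y)b(h,y)/\nu'(h)
$$
if $\nu'(h)\geq e^{-S}N^{-u}$, and $\sigma_h=0$ otherwise. Then $\sum|\sigma_h|\leq1$ and $|\sigma_h|\leq e^{2S}/N$. Identify $[2N]$ with $\Z/2N\Z$ and define there
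$$
V_h(x)=\prod_{\omega\in\{0,1\}^u}f_{(\omega,1)}(x+\omega\cdot h),\qquad B_h(x)=\sum_{y\in[N]}\sigma_h(y)V_h(x+y).
$$
For $x\in[N]$ let
\begin{equation}\label{E:G}
G_h(x)=B_h(x)\prod_{\omega\in\{0,1\}^u\setminus\{0\}}f_{(\omega,0)}(x+\omega\cdot h).
\end{equation}
The functions $G_h$ are bounded, and $\sum_h\nu'(h)G_h$ is within $e^{-S}$ of the function \eqref{E:dual} on $[N]$.

We have $B_h(x)=\sum_\xi\hat\sigma_h(\xi)\hat V_h(\xi)e(\xi x)$, where $\hat\sigma_h(\xi)=\sum_y\sigma_h(y)e(\xi y)$ and $\hat V_h(\xi)=\E_xV_h(x)e(-\xi x)$. Let
$$
\Xi_h=\{\xi:|\hat\sigma_h(\xi)|\geq1/S,\ |\hat V_h(\xi)|\geq e^{-4S}\}.
$$
Since $\sum|\hat V_h|^2\leq1$ and $\sum|\hat\sigma_h|^2\leq2e^{2S}$,
\begin{equation}\label{E:tail}
\sum_{\xi\notin\Xi_h}|\hat\sigma_h(\xi)\hat V_h(\xi)|^2\leq2S^{-2}.
\end{equation}
Let $\Delta_h$ be a maximal dissociated subset of $\Xi_h$. By \eqref{E:chang} we have $|\Delta_h|\ll S^3$. By maximality, every element of $\Xi_h$ is a combination of elements of $\Delta_h$ with coefficients $0,\pm1$.

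\emph{Step 2: sampling.} The given $\phi$ is a convex combination of functions \eqref{E:dual}. Choose one of them at random, and then choose $h$ according to its $\nu'$. Do this $J=S^2$ times independently, and mark the objects of the $j$-th trial with an index $j$. The average of the $G_{j,h_j}$ has mean square distance at most $1/J$ from its expectation. So with probability at least $3/4$,
\begin{equation}\label{E:sample}
\bigl\|\phi-\E_{j\in[J]}G_{j,h_j}\bigr\|_2\leq2/S+e^{-S}.
\end{equation}
Fix the $J$ functions so that this still has probability at least $3/4$ over $\bh=(h_1,\dots,h_J)$.

For each $j$ apply Lemma~\ref{L:cover}, with $R=4S$, to the family $(f_{j,(\omega,1)})_\omega$. The probability that some $h_j$ is exceptional is at most $Je^{-3S}\leq1/4$. Hence, for a set of $\bh$ of density at least $e^{-JS}/2$ in $[N]^{uJ}$, the bound \eqref{E:sample} holds and each element of each $\Delta_{j,h_j}$ is covered by a family in the $j$-th list.

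For such $\bh$, enumerate the elements of $\Delta_{1,h_1},\dots,\Delta_{J,h_J}$ as $\xi_1(\bh),\dots,\xi_K(\bh)$, so that $K\ll S^5$. To ensure $K\geq1$, we also include the frequency $0$, covered by the constant family $1$. Record $K$, and record for each $i$ the trial $j(i)$ and a family $\boldsymbol\psi_i$ covering $\xi_i(\bh)$. There are at most $\exp(S^{O(1)})$ possible records. So the record is constant on a set $E_1$ of density at least $\exp(-S^{O(1)})$, and
\begin{equation}\label{E:product}
\E_{\bh\in[N]^{uJ}}\one_{E_1}(\bh)\prod_{i=1}^K\bigl|\widehat{\boldsymbol\psi}_i(h_{j(i)},\xi_i(\bh))\bigr|\geq e^{-R_1}
\end{equation}
for some $R_1=S^{O(1)}$.

\emph{Step 3: a common period for the frequencies.} For $\mathbf x\in[2N]^K$ put
$$
\Psi(\mathbf x,\bh)=\prod_{i=1}^K\prod_{\omega}\psi_{i,\omega}(x_i+\omega\cdot h_{j(i)}).
$$
By \eqref{E:product}, there is a bounded function $b_1$ supported on $E_1$ with
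$$
\E_{\mathbf x,\bh}\,b_1(\bh)\Psi(\mathbf x,\bh)\,e\Bigl(-\sum_i\xi_i(\bh)x_i\Bigr)\geq e^{-R_1}.
$$
The range of $(\mathbf x,\bh)$ is a disjoint union of translates of $[N]^{K+uJ}$. Apply Lemma~\ref{L:nil} to each, with $R$ a large power of $S$. We obtain disjoint cubes that cover all but a proportion $e^{-R_1}/4$ of the range, and on each of which $\Psi$ varies by at most $e^{-R_1}/4$.

On one of these cubes the average above has modulus at least $3e^{-R_1}/4$. Let $d$ be its difference and $L_1\geq N^{1/S^{O(1)}}$ its side, and let $\mathcal Q$ be its projection to the variables $\bh$. Replacing $\Psi$ by a constant and summing over $\mathbf x$ gives
$$
\E_{\bh\in\mathcal Q}\one_{E_1}(\bh)\prod_{i=1}^K\bigl|\E_{v\in[L_1]}e(d\xi_i(\bh)v)\bigr|\geq e^{-R_1}/2.
$$
So there is a set $E_2\subset E_1\cap\mathcal Q$, of density at least $e^{-R_1}/4$ in $\mathcal Q$, on which every factor is at least $e^{-R_1}/4$. Summing the geometric series, we find
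$$
\|d\xi_i(\bh)\|\leq2e^{R_1}/L_1\qquad(\bh\in E_2,\ i\leq K).
$$

Let $L=\lfloor L_1^{1/2}\rfloor$. We can cover $\mathcal Q$ by at most $(2L_1/L)^{uJ}$ cubes of side $L$ and difference $d$. One of them, say $\{(z_1,\dots,z_J)+d\mathbf v:\mathbf v\in[L]^{uJ}\}$, meets $E_2$ in a set $E$ of relative density at least $\exp(-S^{O(1)})$. For $\bh\in E$, $\xi\in\Xi_{j,h_j}$ and $|v|\leq2L$, we have $\|dv\xi\|\leq4Ke^{R_1}/L\leq1/S$. Together with \eqref{E:tail}, this gives
\begin{equation}\label{E:invariant}
\norm{B_{j,h_j}(\cdot+dv)-B_{j,h_j}}_2\ll1/S\qquad(\bh\in E,\ j\leq J,\ |v|\leq2L).
\end{equation}

\emph{Step 4: the partition.} As $d(L_1-1)<N$, every class modulo $d$ has at least $L$ elements in $[N]$. So $[N]$ has a partition $\cP$ into progressions of difference $d$ and length in $[L,2L)$. For $B=B_{j,h_j}$ with $\bh\in E$, we deduce from \eqref{E:invariant} that
$$
\norm{B-\E(B\,|\,\cP)}_2^2\leq\frac1{NL}\sum_{|v|<2L}\ \sum_{x\in\Z/2N\Z}|B(x+dv)-B(x)|^2\ll S^{-2}.
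$$
Let $\tilde G_{j,h}$ be given by \eqref{E:G} with $B_{j,h}$ replaced by $\E(B_{j,h}\,|\,\cP)$, and put $\tilde\phi=\E_{\bh\in E}\E_{j\in[J]}\tilde G_{j,h_j}$. By \eqref{E:sample}, $\|\phi-\tilde\phi\|_2\ll1/S$.

Finally, let $Q=\{a+dn:n\in[|Q|]\}$ be a part of $\cP$. If $\bh$ is uniform in $E$, then $h_j=z_j+dv$, where $v\in[L]^u$ has a distribution $\nu_j\leq\exp(S^{O(1)})|Q|^{-u}$. Hence
$$
\tilde\phi(a+dn)=\E_{j\in[J]}\sum_v\nu_j(v)\Bigl(\E_{x\in Q}B_{j,z_j+dv}(x)\Bigr)\prod_{\omega\neq0}f_{j,(\omega,0)}\bigl(a+\omega\cdot z_j+d(n+\omega\cdot v)\bigr).
$$
As a function of $n$, this belongs to $\cD_u(|Q|,S^C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:periodic}]
Apply Lemma~\ref{L:step} with $S=\lceil C'/\varepsilon\rceil$, then apply it to each $\phi_Q$ with $S^C$ in place of $S$, and so on. After $t$ rounds we have a partition $\cP$ with $\ell(Q)\geq S^{-O(1)}\ell([N])$ for every part $Q$. We also have a function that is constant on each part and is within $O(1/S)$ of $\phi$ in $L^1$. Then $\norm{\phi-\E(\phi\,|\,\cP)}_1\ll1/S$, and it suffices to take $C'$ large.
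\end{proof}

\section{A progression with many configurations}\label{sec:regular}

We record two properties of the compact convex set $\cD_s(N,0)$. Write
$$
\norm f_*=\max_{\phi\in\cD_s(N,0)}|\E_{x\in[N]}f(x)\phi(x)|.
$$
First, for bounded $f$ supported in $[N]$,
\begin{equation}\label{E:star}
\norm f_{U^s[N]}^{2^s}\ll\norm f_*.
\end{equation}
To see this, cover the range of $h$ in the definition of the norm by $2^s$ translates of $[N]^s$, and absorb the translations into the functions $f_\omega$.

Second, if $\phi\in\cD_s(N,0)$ and $Q\subset[N]$ is a progression of difference $d$ and length $L$, then $2^{-s}\phi|_Q\in\cD_s(L,0)$. Indeed, extend $b$ in \eqref{E:dual} by zero, and write
$$
\sum_h(\cdots)=\sum_{z\in\Z^s}\E_{v\in[L]^s}(\cdots)\big|_{h=z+dv}.
$$
At most $(2N)^s$ points $z$ contribute, and each contributes $N^{-s}$ times an element of $\cD_s(L,0)$.

By Theorem~\ref{T:periodic}, there is therefore a constant $C_0$ with the following property.
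\begin{itemize}
\item[$(*)$] Let $\phi\in\cD_s(N,0)$ and $0<\varepsilon\leq1/2$. Every admissible $Q\subset[N]$ has a partition into admissible progressions $Q'$ with $\ell(Q')\geq\varepsilon^{C_0}\ell(Q)$, such that $\phi$ is within $\varepsilon$ in $L^1(Q)$ of its conditional expectation on this partition.
\end{itemize}

\begin{theorem}\label{T:regular}
There is a constant $C_1$ such that the following holds. Let $0<\delta\leq1/2$, $L_0\geq\delta^{-C_1}$ and $\log N\geq\delta^{-C_1}\log L_0$. If $A\subset[N]$ and $|A|\geq\delta N$, then there is an admissible progression $P\subset[N]$ of length $L\geq L_0$ such that, identifying $P$ with $[L]$,
$$
\cA_L(1;A\cap P)\geq\delta^{k+1}/C_1.
$$
\end{theorem}

\begin{proof}
Let $c_0>0$ be a small constant, chosen below, and put $c_1=2C_0c_0$. Among the admissible progressions $P\subset[N]$, choose one that maximizes $\alpha\,\ell(P)^{c_0}$, where $\alpha=|A\cap P|/|P|$. Comparison with $[N]$ shows that $\alpha\geq\delta$ and $\ell(P)\geq\delta^{1/c_0}\ell([N])$. So $L=|P|\geq L_0$ if $C_1$ is large in terms of $c_0$. Identify $P$ with $[L]$ and put $F=\alpha^{-1}\one_{A\cap P}$. Then $F$ has mean $1$ and $F\leq1/\delta$. By maximality,
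\begin{equation}\label{E:growth}
\E_{x\in Q}F(x)\leq\bigl(\ell(P)/\ell(Q)\bigr)^{c_0}\qquad\text{for all admissible }Q\subset[L].
\end{equation}

Assume that $c_1\leq1/4$. We claim that for each $0<\varepsilon\leq1/2$ there is a function $g_\varepsilon$ on $[L]$ with
\begin{equation}\label{E:model}
0\leq g_\varepsilon\leq\varepsilon^{-c_1},\qquad\E g_\varepsilon=1,\qquad\norm{F-g_\varepsilon}_*\ll\varepsilon^{1/2},
\end{equation}
where the implied constant does not depend on $c_0$.

Fix $\phi\in\cD_s(L,0)$ and put $\varepsilon_j=\varepsilon^{2^j}$ for $j\geq0$. Repeated use of $(*)$ gives successively finer partitions $\cP_0,\cP_1,\dots$ of $[L]$ such that $\phi_j=\E(\phi\,|\,\cP_j)$ satisfies $\norm{\phi-\phi_j}_1\leq\varepsilon_j$, and
$$
\ell(Q)\geq(\varepsilon_0\cdots\varepsilon_j)^{C_0}\ell(P)\geq\varepsilon_j^{2C_0}\ell(P)\qquad(Q\in\cP_j).
$$
By \eqref{E:growth}, $F_j=\E(F\,|\,\cP_j)$ is at most $\varepsilon_j^{-c_1}$. Also $\norm{\phi_{j+1}-\phi_j}_1\leq\varepsilon_j$. Hence
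$$
|\E(F-F_0)\phi|=|\E F(\phi-\phi_0)|=\Bigl|\sum_{j\geq0}\E F_{j+1}(\phi_{j+1}-\phi_j)\Bigr|\leq\sum_{j\geq0}\varepsilon_j^{1-2c_1}\ll\varepsilon^{1/2}.
$$
The function $F_0$ satisfies the first two conditions of \eqref{E:model}, but it depends on $\phi$. Those two conditions define a compact convex set. As in the proof of the dense model theorem in~\cite{Go2}, we apply the minimax theorem to $\operatorname{Re}\E(F-g)\phi$ and obtain one function that works for every $\phi$. Since $\cD_s(L,0)$ is invariant under multiplication by unimodular constants, this proves the claim.

We now compare the counts of $F$ and of its models. If $f,f'\colon[L]\to[0,K]$ with $K\geq1$, then multilinearity, \eqref{E:control} and \eqref{E:star} give
\begin{equation}\label{E:compare}
|\cA_L(1;f)-\cA_L(1;f')|\ll K^{k+1}\bigl(\norm{f-f'}_*^{\kappa/2^s}+L^{-\kappa}\bigr).
\end{equation}
Let $\gamma=\kappa/2^{s+1}$; we may assume that $\kappa\leq1$. Let $\eta>0$ be a small constant, and choose $c_0$ so small that
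$$
(k+1)c_1\leq\gamma/2,\qquad\eta^{-c_1}\leq1+\eta.
$$
Put $\eta_j=2^{-j}\eta$, and let $j_0\geq0$ be least with $\eta_{j_0}^{-c_1}\geq1/\delta$. Then $\eta_{j_0}^{-c_1}\leq2/\delta$ and $j_0\ll_{c_0}\log(2/\delta)$. Apply \eqref{E:compare} to consecutive terms of the sequence $g_{\eta_0},\dots,g_{\eta_{j_0}},F$. This gives
$$
|\cA_L(1;F)-\cA_L(1;g_\eta)|\ll\sum_{j\geq0}\eta_j^{\gamma/2}+O_{c_0}(\delta^{-k-2}L^{-\kappa}).
$$
Moreover $g_\eta\leq1+\eta$ and $\E g_\eta=1$, so $\norm{g_\eta-1}_1\leq2\eta$. Therefore
$$
\cA_L(1;F)=\cA_L(1;[L])+O(\eta^{\gamma/2})+O_{c_0}(\delta^{-k-2}L^{-\kappa}).
$$
The first term on the right is $\gg1$ for large $L$. Choosing $\eta$, then $c_0$, and then $C_1$, we get $\cA_L(1;F)\gg1$. Multiplying by $\alpha^{k+1}\geq\delta^{k+1}$ completes the proof.
\end{proof}

\section{Recurrence}\label{sec:recurrence}

Let $\Lambda'$ be the restriction of $\Lambda$ to the primes. Theorems~\ref{T:density} and~\ref{T:recurrence} both follow from the next result.

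\begin{theorem}\label{T:count}
There is $C=C(k,m)$ such that, if $0<\delta\leq1/2$, $N\geq\exp(\delta^{-C})$, and $A\subset[N]$ has $|A|\geq\delta N$, then
$$
\cA_N\bigl(\Lambda'(\cdot-\tau);A\bigr)\geq\exp(-\delta^{-C}).
$$
\end{theorem}

\begin{proof}
We may assume that $\delta$ is smaller than any given constant. Put
$$
L=\lceil\exp(\delta^{-C_1-2})\rceil,\qquad z=L^{5\cdot2^s},\qquad w=\delta^{-C_3},\qquad W=\prod_{p\leq w}p,
$$
where $C_3$ is so large that
\begin{equation}\label{E:w}
w\geq(\log z)^{C_2},\qquad w^{-1/2^{s+2}}\leq\delta^{k+2}.
\end{equation}
We assume that $\log N$ exceeds a sufficiently large power of $w$. Let $M=\lfloor N^{1/m}\rfloor$, and let $Z,\Lambda^\sharp,q_0$ be as in Theorem~\ref{T:primes}.

\emph{Step 1: the primes up to $w$.} Some residue class modulo $W^m$ meets $[N]$ in a progression on which $A$ has density at least $\delta$. Identifying it with $[N']$, we obtain $A'\subset[N']$ with $|A'|\geq\delta N'$ and $N'\asymp N/W^m$. Put $M'=\lfloor N'^{1/m}\rfloor$.

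Let $\cR$ be the set of primes in $(w,Z]$, and let $r_p\equiv\tau W^{-1}$ modulo $p$. These classes are nonzero, and $\Lambda_Z(Wn-\tau)\geq\theta_\cR(n)$. Hence the weight $\theta^*(n)=\one_{W\mid n}\Lambda_Z(n-\tau)$ satisfies
\begin{equation}\label{E:Wtrick}
\cA_N(\theta^*;A)\gg W^{-m-1}\cA_{N'}(\theta_\cR;A').
\end{equation}

\emph{Step 2: the primes between $w$ and $z$.} Let $\cR'=\{p\in\cR:p\leq z\}$. We claim that
\begin{equation}\label{E:claim}
\cA_{N'}(\theta_{\cR'};A')\geq2L^{-4}.
\end{equation}
Put $M''=\lfloor(N'/2L)^{1/m}\rfloor$ and $X=2LM''$. Call $a'\in[X]$ \emph{exceptional} if the conclusion of Lemma~\ref{L:dilates} for $\cR'$ fails at $a'$ for some $H\in[w,2L]$. There are at most $2LX/z$ exceptional numbers. Call $a\in[M'']$ \emph{good} if no product $ab$ with $b\leq2L$ is exceptional. At most $8L^3M''/z\leq M''/2$ values of $a$ are not good.

We now average as in Varnavides's argument~\cite{Va}. Fix a good $a$, and partition $[N']$ into progressions of difference $a^m$ and length in $[L,2L)$. The set $A'$ has density at least $\delta/2$ in at least $\delta N'/(4L)$ of them. In each of these, apply Theorem~\ref{T:regular} with $\delta/2$ and $L_0=e^{1/\delta}$. We get a progression $P$, of difference $(ab)^m$ with $b\leq2L$ and of length $L'\in[e^{1/\delta},2L)$, such that
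$$
\cA_{L'}(1;A'\cap P)\gg\delta^{k+1}.
$$
The integer $H=\lfloor L'^{1/m}\rfloor$ lies in $[w,2L]$, and $ab$ is not exceptional. So \eqref{E:weight} and \eqref{E:w} give
$$
\cA_{L'}\bigl(\theta_{\cR'}(ab\,\cdot);A'\cap P\bigr)=\cA_{L'}(1;A'\cap P)+O(\delta^{k+2})>0.
$$
Thus there are $x\in P$ and $n=abj$, with $1\leq bj\leq2L$, such that
\begin{equation}\label{E:pair}
\theta_{\cR'}(n)\geq1,\qquad x,\ x+n^m,\ \dots,\ x+kn^m\in A'.
\end{equation}
In particular $n\leq M'$.

For a fixed $a$, different parts of the partition give different points $x$. A given $n$ arises from at most $2L$ values of $a$. As $M''\geq M'/(4L)$, the number of pairs $(x,n)$ satisfying \eqref{E:pair} is at least
$$
\frac{M''}2\cdot\frac{\delta N'}{4L}\cdot\frac1{2L}\geq\frac{\delta N'M'}{64L^3}.
$$
This proves \eqref{E:claim}.

\emph{Step 3: the primes between $z$ and $Z$.} We have $z\leq Z\leq\exp((\log M')^{1/8})$. By Lemma~\ref{L:large} and \eqref{E:weight}, replacing $\cR'$ by $\cR$ in \eqref{E:claim} causes an error $O(L^{-5}\log L)$. So $\cA_{N'}(\theta_\cR;A')\geq L^{-4}$. Since $W\leq4^w$ and $L\leq e^w$, \eqref{E:Wtrick} gives
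\begin{equation}\label{E:cramer}
\cA_N(\theta^*;A)\geq e^{-O(w)}.
\end{equation}

\emph{Step 4: the von Mangoldt function.} We set $\Lambda^\sharp(0)=0$, and note that $\Lambda^\sharp\geq0$. Translating the functions in Theorem~\ref{T:primes} by $\tau$ changes their $U^s[M]$ norms by $O(M^{-1/2^s}\log M)$, which is negligible.

If $q_0>e^{w^2}$, then Theorem~\ref{T:primes} and \eqref{E:weight} allow us to replace $\Lambda_Z$ by $\Lambda^\sharp$ with an error $O(e^{-cw^2})$. If $q_0\leq e^{w^2}$, then for $n\geq2$,
$$
\Lambda^\sharp(n)\geq(1-2^{\beta-1})\Lambda_Z(n)\gg e^{-w^2}\Lambda_Z(n).
$$
In both cases \eqref{E:cramer} implies that
$$
\cA_N\bigl(\Lambda^\sharp(\cdot-\tau);A\bigr)\geq e^{-O(w^2)}.
$$
By Theorem~\ref{T:primes} and \eqref{E:weight}, replacing $\Lambda^\sharp$ by $\Lambda$ costs $O(\exp(-(\log M)^{c_s}))$. Removing the higher prime powers costs $O(M^{-1/3})$. Both errors are negligible when $\log N$ exceeds a large power of $w$. As $w=\delta^{-C_3}$, the theorem follows.
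\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:density}]
Apply Theorem~\ref{T:count} with $\delta=(\log N)^{-1/C}$. The count is positive, so $A$ contains $x,x+n^m,\dots,x+kn^m$ for some $n\geq1$ with $n-\tau$ prime.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:recurrence}]
Let $M_1=\lfloor M\rfloor-1$ and $N=M_1^m$. For $x\in X$ put $A_x=\{y\in[N]:T^yx\in A\}$. The set of $x$ with $|A_x|\geq\delta N/2$ has measure at least $\delta/2$. Apply Theorem~\ref{T:count} to these sets and integrate over $x$. By the invariance of $\mu$,
$$
\E_{n\in[M_1]}\Lambda'(n-\tau)\,\mu\bigl(A\cap T^{-n^m}A\cap\dots\cap T^{-kn^m}A\bigr)\geq\frac\delta2\exp\bigl(-(\delta/2)^{-C}\bigr).
$$
Here $\Lambda'(n-\tau)\leq\log M$, and $(\log M)/M_1\ll1/\pi(M)$ by Chebyshev's bound. The result follows on increasing $C$.
\end{proof}

\section{Further generalizations}

Theorem~\ref{T:density} applies to any pattern $x+a_i(p+\tau)^m$ with fixed integers $a_i$, since such a pattern lies in a configuration~\eqref{E:pattern} of greater length. It also shows that every coloring of $[N]$ with $r\geq2$ colors has a monochromatic configuration~\eqref{E:pattern} once $N\geq\exp(r^C)$.

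We do not reach the quasipolynomial bound that~\cite{OA} obtains for unrestricted differences. Our exponent $c$ is small, and so we cannot decide whether every set with divergent sum of reciprocals contains the configurations~\eqref{E:pattern}. One obstacle is visible in \eqref{E:growth}: a constant gain in density costs a constant factor in the logarithm of the length. Going further would seem to require working on nil-Bohr sets in place of progressions, as in~\cite{OA}, while keeping track of the sieve.

Our argument also uses that $n\mapsto n^m$ is homogeneous, both when passing to admissible progressions and in the averaging over $a$. It would be interesting to obtain a polylogarithmic bound for the general polynomial patterns of~\cite{WZ}.

\end{document}
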